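\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[round,authoryear]{natbib}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{lemma*}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\err}{\mathsf{e}}
\newcommand{\var}{\mathrm{var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\head}[1]{\par\medskip\noindent\textbf{#1}\\}

\title{Hydrodynamic limit and coarsening of condensing zero-range processes}
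\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study symmetric zero-range processes whose jump rates converge as the occupation number grows. On grids that approximate a compact Riemannian manifold, we prove that the density follows $\partial_t\rho=\Delta\Phi(\rho)$ from every continuous initial profile. This includes profiles above the condensation threshold, for which the equation is a Stefan problem. We then determine how the excess mass is stored. On the discrete torus, for rates $1+b/k$ with $b>3$, it sits at time $t$ in piles of height $t^{\alpha+o(1)}$, where $\alpha=1/3$ in dimension one and $\alpha=1/2$ in all higher dimensions. These are the coarsening exponents predicted in the physics literature.
\end{abstract}

\section{Introduction}

A hydrodynamic limit describes the large-scale density of a conservative particle system by a partial differential equation. For lattices there is an extensive theory, see \citet{KL}. With particles on curved membranes in mind, \citet{GR} carried the question to a compact Riemannian manifold $M$. They introduced uniformly approximating grids and derived the heat equation from the symmetric exclusion process. Later work treats equilibrium fluctuations \citep{GR2}, complete manifolds and principal bundles \citep{JRV}, and killing \citep{IKT}. All these papers concern exclusion processes, for which the diffusion is linear.

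Our aim is to treat interactions that make the equation nonlinear and may make the particles aggregate. In a zero-range process, a site with $k$ particles emits one at rate $g(k)$. If $g$ decreases slowly to a positive limit, as in the example $g(k)=1+b/k$, $b>2$, of \citet{Evans}, homogeneous equilibria exist only up to a critical density $\rho_c$. Any further mass condenses into high piles. There are two basic predictions for the dynamics. First, the density should solve
\[
\partial_t\rho=\Delta\Phi(\rho),\qquad \Phi\text{ constant on }[\rho_c,\infty).
\]
Second, the piles should coarsen. For Evans' rates, their height at time $t$ should be of order $t^{1/3}$ in dimension one and $t^{1/2}$ in higher dimensions, with a logarithmic correction in dimension two \citep{God,GSS,EH}.

To our knowledge neither prediction has been proved, even on the flat torus. \citet{Sta} obtained the hydrodynamic limit for subcritical profiles. For general profiles \citet{LS} obtained a generalized Young measure solution, which does not identify the limit. Rigorous work on the dynamics of the condensate covers a fixed number of sites \citep{BJL}, the motion of a single, fully formed condensate \citep{AGL}, and the mean-field equation \citep{GJ,Sch}. We prove the first prediction on every uniformly approximating grid (theorem~\ref{thmA}). We prove the second on the discrete torus, at the level of exponents and for $b>3$ (theorem~\ref{thmB}).

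In section~\ref{model} we define the process and prove a one-block estimate that needs no translation invariance. As in \citet{GPV}, its input is the dissipation of entropy. In section~\ref{hydro} we derive the hydrodynamic equation by following a negative Sobolev norm. The use of such quadratic functionals goes back to \citet{Var} and \citet{CY}. We apply the norm to the configuration without any smoothing, and the contribution of the piles then has the right sign. In section~\ref{coarse} we prove the coarsening law. The main step is the bound $t^{-\alpha+o(1)}$ on the entropy per site. It rests on a logarithmic Sobolev-type inequality in which the high piles act as reservoirs for all other sites. The entropy bound forces the piles to be large. Combined with the idea of \citet{KO} that dissipation limits the speed of coarsening, it also prevents them from being too large.

\section{The zero-range process on a grid}\label{model}

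\subsection{Model}

\head{The grids}
Let $M$ be a compact, connected Riemannian manifold without boundary, of dimension $d\geq1$, with normalized volume $\bar V$ and Laplace-Beltrami operator $\Delta_M$. A grid is a set $G_N\subset M$ of $N$ points with symmetric rates $r(x,y)\geq0$. The number $N$ may run through a subsequence. We write
\[
\Delta_Nf(x)=\sum_yr(x,y)(f(y)-f(x)),\qquad P^N_t=e^{t\Delta_N},\qquad \la f,f'\ra=\frac1N\sum_xf(x)f'(x).
\]

\begin{defi}[\citealp{GR}]
The grids are \emph{uniformly approximating} if $\la|\Delta_N\phi-\Delta_M\phi|,1\ra\to0$ for every $\phi\in C^\infty(M)$.
\end{defi}

We have absorbed the time scale into the rates. \citet{GR} show that independent uniform points with suitable kernel weights almost surely give such grids. The discrete torus of side $L$ with nearest neighbour rates $L^2$ is another example. By the Banach-Steinhaus theorem, the convergence in the definition is uniform on compact subsets of $C^\infty(M)$.

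\begin{lemma}\label{grid}
For uniformly approximating grids and $t>0$, the measures $\frac1N\sum_{x,y}P_t^N(x,y)\delta_{(x,y)}$ converge weakly to the joint law at times $0$ and $t$ of the stationary diffusion generated by $\Delta_M$. In particular $\frac1N\tr P^N_t\to0$.
\end{lemma}
\begin{proof}
A smooth $\phi$ can be written as $\int\phi\,\dd\bar V+\Delta_M\psi$. Since $\la\Delta_N\psi,1\ra=0$, we get $\la\phi,1\ra\to\int\phi\,\dd\bar V$. Since $P^N_t$ is an $L^1$ contraction, Duhamel's formula gives $\la|P^N_t\phi-e^{t\Delta_M}\phi|,1\ra\to0$. This proves the first claim. The second follows because the diagonal is a closed null set for the limit.
\end{proof}

\head{The process}
Throughout, $\N=\{0,1,\dots\}$ and
\begin{equation}\label{rates}
g(0)=0,\qquad g(k)>0\ \text{ for }k\geq1,\qquad \lim_{k\to\infty}g(k)=1.
\end{equation}
No monotonicity is assumed. The zero-range process $\eta(t)\in\N^{G_N}$ has generator
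\[
\cL F(\eta)=\sum_{x,y}r(x,y)g(\eta_x)\big[F(\eta-\delta_x+\delta_y)-F(\eta)\big],
\]
and we denote its law at time $t$ by $\mu_t$.

\head{Equilibria}
Put $g(k)!=g(1)\cdots g(k)$. For $0\leq\lambda<1$ let $\nu_\lambda$ be the probability measure on $\N$ proportional to $\lambda^k/g(k)!$. The product $\nu_\lambda^{\otimes N}$ is reversible. The mean $R(\lambda)$ of $\nu_\lambda$ increases to a limit $\rho_c\in(0,\infty]$ as $\lambda\uparrow1$. If $\rho_c<\infty$, then $\nu_1$ exists as well and $R(1)=\rho_c$. Let $\Phi=R^{-1}$ on $[0,\rho_c)$ and $\Phi=1$ on $[\rho_c,\infty)$. This function is continuous and non-decreasing.

Both main proofs use, for $v\geq0$, the function
\[
W_v(k)=g(k)-(g(k)-\Phi(v))(k-v).
\]
Suppose $\nu_\lambda$ has finite mean. Under $\nu_\lambda$ the means of $g(k)$ and $kg(k)$ are $\lambda$ and $\lambda(R(\lambda)+1)$. Hence
\begin{equation}\label{sign}
\nu_\lambda(W_v)=-(\lambda-\Phi(v))(R(\lambda)-v)\leq0.
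\end{equation}

\subsection{Local equilibrium}

This subsection applies to any finite set with symmetric rates.

\head{Dissipation}
For a probability measure $\mu$ on configurations, define
\[
\Psi_x(\eta)=\sqrt{g(\eta_x+1)\mu(\eta+\delta_x)},\qquad \cD(\mu)=\sum_\eta\la\Psi(\eta),-\Delta_N\Psi(\eta)\ra .
\]
A change of variables gives
\begin{align}
\E_\mu[g(\eta_x)F(\eta)]&=\sum_\eta\Psi_x(\eta)^2F(\eta+\delta_x),\label{ibp}\\
\E_\mu\cL F&=-\sum_\eta\sum_{\{x,y\}}r(x,y)(\Psi_x^2-\Psi_y^2)(\eta)\big[F(\eta+\delta_x)-F(\eta+\delta_y)\big].\label{gen}
\end{align}
Let $H$ denote relative entropy. Apply \eqref{gen} to $F=\log(\mu_t/\nu_\lambda^{\otimes N})$ on each finite set of configurations with a given particle number, and sum. This gives the usual inequality, understood in integrated form,
\begin{equation}\label{diss}
\frac{\dd}{\dd t}\frac1NH(\mu_t|\nu_\lambda^{\otimes N})\leq-4\cD(\mu_t).
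\end{equation}
Since $-\log\nu_{1/2}(k)\leq C(1+k)$, every initial law satisfies
\begin{equation}\label{total}
\int_0^\infty\cD(\mu_t)\,\dd t\leq C\big(1+\E\la\eta(0),1\ra\big).
\end{equation}

\head{A one-block estimate}
For a probability measure $p$ on $\N$ put
\[
F_k(p)=g(k+1)p(k+1)-p(g)p(k),\qquad\text{where } p(g)=\sum_jp(j)g(j).
\]
If all $F_k(p)$ vanish, then $p=\nu_\lambda$ with $\lambda=p(g)\leq1$. For a probability vector $a$ on the sites, let $p^a(k)=\sum_ya_y\1_{\eta_y=k}$, and let $\var_a$ denote variance with respect to $a$.

\begin{lemma}\label{oneblock}
For each integer $q\geq1$ there is a constant $C_q$, depending only on $q$ and $g$, such that for all $\mu$, $a$ and $k$
\[
\E_\mu F_k(p^a)^{2q}\leq C_q\Big(\|a\|_\infty^q+\sum_\eta\var_a\Psi(\eta)\Big).
\]
\end{lemma}
\begin{proof}
Write $F=F_k(p^a)=\sum_ya_yg(\eta_y)[\1_{\eta_y=k+1}-p^a(k)]$. Put $\varpi=\|a\|_\infty$ and $X=\E_\mu(|F|+\varpi)^{2q}$. The functions $F$ and $p^a(k)$ are bounded, and adding a particle changes them by $O(\varpi)$. By \eqref{ibp},
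\[
\E_\mu F^{2q}=\sum_\eta\sum_ya_y\Psi_y(\eta)^2\big[\1_{\eta_y=k}-p^a(k)(\eta+\delta_y)\big]F(\eta+\delta_y)^{2q-1}.
\]
By \eqref{ibp} again, replacing $\eta+\delta_y$ by $\eta$ costs at most $C\varpi\E_\mu(|F|+\varpi)^{2q-2}\leq C\varpi X^{1-1/q}$. After the replacement the bracket has $a$-mean zero, so we may subtract $a(\Psi)^2$ from $\Psi_y^2$. The sum over $y$ is then at most $2|F|^{2q-1}(a(\Psi^2)\var_a\Psi)^{1/2}$. Also $\sum_\eta F^{4q-2}a(\Psi^2)\leq CX$, by \eqref{ibp}. Therefore
\[
X\leq C\varpi^{2q}+C\varpi X^{1-1/q}+C\Big(X\sum_\eta\var_a\Psi\Big)^{1/2},
\]
and Young's inequality finishes the proof.
\end{proof}

\section{Hydrodynamic limit of the zero-range process}\label{hydro}

\subsection{Hydrodynamic equation}

Let $\rho_0:M\to[0,\infty)$ be continuous. A weak solution of $\partial_t\rho=\Delta_M\Phi(\rho)$ is a bounded measurable $\rho\geq0$ such that, for all $t$ and all smooth $\phi$,
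\begin{equation}\label{pde}
\int\phi\rho_t\,\dd\bar V=\int\phi\rho_0\,\dd\bar V+\int_0^t\!\!\int\Phi(\rho_s)\Delta_M\phi\,\dd\bar V\dd s.
\end{equation}
Existence and uniqueness follow from the classical monotonicity method \citep{Bre}. We recall the argument below.

\head{Initial configurations}
We assume that
\begin{equation}\label{init}
\E\big\la\eta(0)-\rho_0,(1-\Delta_N)^{-1}(\eta(0)-\rho_0)\big\ra\to0 .
\end{equation}
This implies that $\E\la\eta(0),1\ra^2$ is bounded. By lemma~\ref{grid} we have $\frac1N\tr(1-\Delta_N)^{-1}\to0$. So \eqref{init} holds whenever the $\eta_x(0)$ are independent with means $\rho_0(x)$ and bounded variances.

\head{Main result}
The following theorem places no restriction on the size of $\rho_0$ relative to $\rho_c$.

\begin{thm}\label{thmA}
Consider uniformly approximating grids on $M$, and assume \eqref{rates} and \eqref{init}. Let $\rho$ solve \eqref{pde}. Then for all $T>0$ and all continuous $\phi$,
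\[
\sup_{t\leq T}\Big|\frac1N\sum_{x\in G_N}\phi(x)\eta_x(t)-\int\phi\rho_t\,\dd\bar V\Big|\longrightarrow0\qquad\text{in probability.}
\]
\end{thm}

\begin{rmk}
Weak convergence of the initial empirical measure cannot replace \eqref{init}. On the torus of side $L$ in dimension $d\geq3$, any profile can be approximated weakly by piles of height $L^{5/2}$. Each pile emits $O(L^2)$ particles per unit of time, so that profile does not move at all.
\end{rmk}

\subsection{Proof of convergence}

\head{The contribution of the piles}
The usual route would be a two-blocks estimate. We only need the following inequality.

\begin{lemma}\label{replace}
For every continuous $v:[0,t]\times M\to[0,\infty)$,
\[
\limsup_{N\to\infty}\int_0^t\frac1N\sum_x\E\,W_{v_s(x)}(\eta_x(s))\,\dd s\leq0.
\]
\end{lemma}
\begin{proof}
Pass to a subsequence that realizes the upper limit. By lemma~\ref{grid} we can let $\epsilon=\epsilon_N\to0$ so slowly that $\frac1N\tr P^N_{2\epsilon}\to0$ and $\frac1N\sum_{x,y}P^N_\epsilon(x,y)\,\mathrm{dist}(x,y)\to0$. The vectors $a^x=P^N_\epsilon(x,\cdot)$ satisfy
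\[
\|a^x\|_\infty^2\leq P^N_{2\epsilon}(x,x),\qquad \frac1N\sum_x\var_{a^x}\Psi=\la\Psi,(1-P^N_{2\epsilon})\Psi\ra\leq2\epsilon\la\Psi,-\Delta_N\Psi\ra .
\]
Choose $s\in[0,t]$ and $x\in G_N$ uniformly, and consider the pair $(v_s(x),p^{a^x}(\eta(s)))$. The expected mean of the second component is bounded. So along a further subsequence the pair converges in law to some $(v,p)$, where $p$ is a probability measure with finite mean. Lemma~\ref{oneblock} with $q=2$, together with \eqref{total}, shows that all $F_k(p)$ vanish almost surely. Thus $p=\nu_\lambda$ for a random $\lambda$.

Fix $\gamma>0$. Since $g(k)\to1$ and $\Phi\leq1$, we have $W_v(k)-\gamma k\to-\infty$ as $k\to\infty$, uniformly for bounded $v$. Hence $W^n_v(k)=\max(W_v(k)-\gamma k,-n)$ is bounded, and it is continuous in $v$ uniformly in $k$. Since $P^N_\epsilon$ is doubly stochastic, the limit in the lemma is at most $Ct\gamma+t\,\E\,\nu_\lambda(W^n_v)$. Let $n\to\infty$, use \eqref{sign}, and let $\gamma\to0$.
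\end{proof}

\head{A smooth approximation}
Fix $\delta\in(0,1)$. In the rest of this section, $C$ does not depend on $\delta$ or $N$. Choose a smooth $v_0$ with values in $I=[0,\max\rho_0]$, with the same integral as $\rho_0$, and with $|v_0-\rho_0|\leq\delta$. Choose a smooth $\Phi_\delta$ with $\Phi_\delta'>0$ and $|\Phi_\delta-\Phi|\leq\delta$ on $I$. The uniformly parabolic equation $\partial_tv=\Delta_M\Phi_\delta(v)$ has a smooth solution with values in $I$. For a weak solution $\rho$, in the norm $\|f\|_{-1}^2=\int f(-\Delta_M)^{-1}f\,\dd\bar V$,
\begin{equation}\label{stab}
\frac{\dd}{\dd t}\|\rho_t-v_t\|_{-1}^2=-2\int(\Phi(\rho_t)-\Phi_\delta(v_t))(\rho_t-v_t)\,\dd\bar V\leq C\delta .
\end{equation}
So $v_t\to\rho_t$ weakly as $\delta\to0$, and $\rho$ is unique. The same computation for two values of $\delta$ shows that $v$ is Cauchy in this norm and that $\Phi(v)$ is Cauchy in measure. Monotonicity of $\Phi$ identifies the limit as a weak solution, which gives existence.

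\head{The discrete norm}
Put $\sG=(\delta-\Delta_N)^{-1}$, $\zeta=\eta(t)-v_t$ and $Q_t=\la\zeta,\sG\zeta\ra$. By \eqref{init}, $\E Q_0\leq2\delta+o(1)$. Let $\mathsf d(x)=\sG(x,x)$, so that $\la\mathsf d,1\ra\to0$ by lemma~\ref{grid}. We have
\[
\sum_yr(x,y)\big[\sG(x,x)+\sG(y,y)-2\sG(x,y)\big]=\Delta_N\mathsf d(x)+2-2\delta\,\mathsf d(x).
\]
With $e_t=(\Delta_N-\Delta_M)\Phi_\delta(v_t)$, it follows that
\[
(\partial_t+\cL)Q\leq2\la g(\eta)-\Phi_\delta(v),\delta\sG\zeta-\zeta\ra+2\la e,\sG\zeta\ra+2\la g(\eta),1\ra+\cL\la\mathsf d,\eta\ra .
\]
We estimate these terms in turn.
\begin{itemize}
\item Since $g$ is bounded and $\la\delta\sG\zeta,\delta\sG\zeta\ra\leq\delta Q$, the term containing $\delta\sG\zeta$ is at most $Q+C\delta$.
\item The function $\sG e=\sG(\delta-\Delta_M)\Phi_\delta(v)-\Phi_\delta(v)$ is bounded uniformly in $N$, and $\la|e|,1\ra\to0$. So $2\la e,\sG\zeta\ra\leq Q+\la e,\sG e\ra=Q+o(1)$.
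\item Replacing $\Phi_\delta$ by $\Phi$ in the term containing $-\zeta$ costs at most $C\delta$ in expectation. Together with $2\la g(\eta),1\ra$, that term then becomes $2\la W_v(\eta),1\ra$.
\item The entries of $\sG$ are non-negative, so $\la\mathsf d,\eta\ra^2\leq\la\mathsf d,1\ra\la\eta,\sG\eta\ra\leq\la\mathsf d,1\ra(2Q+C/\delta)$. Hence $0\leq\la\mathsf d,\eta\ra\leq Q/2+o(1)$.
\end{itemize}
For $t\leq T$ we obtain
\[
\tfrac12\E Q_t\leq C\delta+o(1)+2\int_0^t\E Q_s\,\dd s+2\int_0^t\E\la W_{v_s}(\eta(s)),1\ra\,\dd s .
\]
The last integral is bounded uniformly in $N$. Gronwall's inequality, lemma~\ref{replace} and Fatou's lemma give $\limsup_N\E Q_t\leq C\delta$.

\head{Conclusion}
For smooth $\phi$ we have $\la\phi,\zeta\ra^2\leq\la\phi,(\delta-\Delta_N)\phi\ra Q\leq C_\phi Q$. Let $N\to\infty$ and then $\delta\to0$. By \eqref{stab}, this proves the convergence at each fixed time. Moreover, $\la\phi,\eta(t)-\eta(0)\ra$ is the sum of $\int_0^t\la\Delta_N\phi,g(\eta(s))\ra\dd s$ and a martingale. The integral is Lipschitz in $t$ uniformly in $N$, and the martingale has variance $O(1/N)$. By Doob's inequality the convergence is uniform on $[0,T]$. It extends to continuous $\phi$ by approximation, since the mass is conserved. This proves theorem~\ref{thmA}.\qed

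\section{Coarsening of the condensate}\label{coarse}

According to theorem~\ref{thmA}, a profile that is everywhere supercritical does not move. In this section we show that the underlying configuration keeps evolving, and we find the speed at which it does so.

\subsection{Model and main result}

We now work on the discrete torus $(\Z/L\Z)^d$, with $N=L^d$, $r(x,y)=1$ for nearest neighbours and $r(x,y)=0$ otherwise. Time is no longer speeded up, so the hydrodynamic scale is $t\asymp L^2$. In addition to \eqref{rates} we assume that
\[
g(k)=1+\frac bk+O(k^{-2})\qquad\text{with }b>3 .
\]
Then $\rho_c<\infty$, and $\nu:=\nu_1$ satisfies $\nu(k)\asymp(1+k)^{-b}$. The variables $\eta_x(0)$ are i.i.d., with a fixed law that has finite variance and mean $\rho>\rho_c$. Set
\[
\alpha=\tfrac13\quad\text{if }d=1,\qquad\qquad\alpha=\tfrac12\quad\text{if }d\geq2 .
\]

\begin{thm}\label{thmB}
Let $0<\epsilon<\alpha$. As $t\to\infty$, uniformly over all tori with $N\geq t^\alpha$,
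\[
\E\Big[\eta_x(t)\,\1\{t^{\alpha-\epsilon}\leq\eta_x(t)\leq t^{\alpha+\epsilon}\}\Big]\longrightarrow\rho-\rho_c
\qquad\text{and}\qquad \E\big[\eta_x(t)^2\big]=t^{\alpha+o(1)} .
\]
\end{thm}

\begin{rmk}
The condition $N\geq t^\alpha$ only says that there is enough mass to form a pile of height $t^\alpha$. So the theorem follows the system through the whole coarsening regime, up to time $L^3$ if $d=1$ and $L^{2d}$ if $d\geq2$. It does not identify logarithmic corrections or the limiting distribution of the heights. We also leave open the range $2<b\leq3$ and the extension to curved grids.
\end{rmk}

Put $h(\mu)=\frac1NH(\mu|\nu^{\otimes N})$. Most of the work goes into the following bound.

\begin{prop}\label{decay}
As $T\to\infty$, uniformly over $N\geq T^\alpha$, we have $h(\mu_T)\leq T^{-\alpha+o(1)}$.
\end{prop}

\head{Notation}
We write $\Delta=\Delta_N$, $\zeta=\eta-\rho$ and $(f,f')=\sum_xf(x)f'(x)$. Norms $\|\cdot\|_p$ refer to counting measure. For a box $\Lambda$, let $\cE_\Lambda(f)$ be the sum of $(f(x)-f(y))^2$ over the edges inside $\Lambda$. All our boxes have comparable side lengths, so they satisfy the Poincar\'e inequality with constant $C(\operatorname{diam}\Lambda)^2$. All measures $\mu$ below are translation invariant with density $\rho$. In particular
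\begin{equation}\label{local}
\sum_\eta\cE_\Lambda(\Psi(\eta))\leq|\Lambda|\cD(\mu).
\end{equation}

\head{Quantitative local equilibrium}
Call $p$ \emph{$n$-balanced} if $|F_k(p)|\leq n^{-4b-12}$ for all $k\leq n^4$. The function $W_\rho$ is now bounded. In the appendix we show that, for large $n$, an $n$-balanced $p$ satisfies
\begin{equation}\label{bal}
\sum_{k<n}kp(k)\leq\rho_c+\frac Cn,\qquad p(W_\rho)\leq-c\,|p(g)-1|+\frac Cn .
\end{equation}
If $a$ is supported on a box $\Lambda$ and $a\leq C/|\Lambda|$, then lemma~\ref{oneblock} and \eqref{local} give
\begin{equation}\label{unbal}
\mu(p^a\text{ is not $n$-balanced})\leq C_q\,n^{4+2q(4b+12)}\big(|\Lambda|^{-q}+(\operatorname{diam}\Lambda)^2\cD(\mu)\big).
\end{equation}

\head{Choice of scales}
For the proof of proposition~\ref{decay}, fix $0<\epsilon<1/(20d)$ and put
\[
q=\lceil1/\epsilon\rceil,\qquad\gamma=\frac{\epsilon}{4+2q(4b+12)},\qquad\gamma'=\frac{\gamma}{d+3},\qquad\Theta=T^{1-2\gamma'} .
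\]
From now on $T$ is large and $N\geq T^\alpha$. Constants may depend on $\epsilon$, but not on $T$ or $L$.

If $\sqrt\Theta\leq L/2$, let $B$ be a cube of side $\lfloor\sqrt\Theta\rfloor$ containing the origin. Otherwise let $B$ be the whole torus. In both cases $|B|\geq T^\alpha$ and $(\operatorname{diam}B)^2\leq C\Theta$. Choose a cutoff $0\leq\beta\leq1$ that vanishes on $B^c$ and on the neighbours of $B^c$, with $|\nabla\beta|\leq C\Theta^{-1/2}$ and $\sum\beta\geq c|B|$. Let $\Delta_B$ be the Laplacian of the graph induced on $B$. Then $J=(1-\Theta\Delta_B)^{-1}$ is a symmetric Markov kernel on $B$.

\subsection{The mass stays spread out}

The piles can act as reservoirs only if they are not too far apart. This is guaranteed by the event
\[
\mathcal S=\big\{(\beta\zeta,J\beta\zeta)\leq|B|/\log T\big\}.
\]
We estimate its probability by a local version of the argument in section~\ref{hydro}.

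\begin{lemma}\label{spread}
For all $t\leq T$ we have $\mu_t(\mathcal S^c)\leq CT^{-\alpha+5\epsilon}$.
\end{lemma}
\begin{proof}
Let $\kappa=1/T$ and $\sG=(\kappa-\Delta)^{-1}$. The return probability of the walk at time $s$ is at most $C(s^{-1/2}+1/N)$, so $\kappa\sG(x,x)\leq CT^{-\alpha}$. Let $\theta$ be the periodization of $\exp(-\sqrt{1+\kappa|x|^2})$, normalized by $\|\theta\|_2=1$. Then
\[
|\nabla^j\theta|\leq C\kappa^{j/2}\theta\quad(j\leq3),\qquad\|\theta\|_\infty^2\leq CT^{-\alpha},\qquad\|\theta\|_\infty\|\theta\|_1\leq C,
\]
and $\theta^{-2}\leq CT^{d\gamma'}|B|$ on $B$. Put $U=\sG(\theta\zeta)$ and $Q=(\theta\zeta,U)=\kappa\|U\|_2^2+\|\nabla U\|_2^2$.

\smallskip\noindent\emph{The drift of $Q$.}
A jump from $x$ to $y$ changes $Q$ by
\begin{equation}\label{jump}
2(\theta_yU_y-\theta_xU_x)+\sG(x,x)(\theta_y-\theta_x)^2+2\theta_x\theta_y(\sG(x,x)-\sG(x,y)).
\end{equation}
The differences $\sG(x,x)-\sG(x,y)$ are non-negative, and their sum over the neighbours $y$ of $x$ is at most $1$. Put $u=g(\eta)-1$. Since $\Delta U=\kappa U-\theta\zeta$, we get
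\[
\cL Q\leq2(\theta^2,W_\rho(\eta))+2(u,\cK U)+CT^{-\alpha},\qquad
\cK U=(\kappa\theta+\Delta\theta)U+\sum_{|e|=1}\nabla_e\theta\,\nabla_eU .
\]
Let a bar denote the average over the cube of side $\ell=\lceil T^\epsilon\rceil$ based at $x$. To replace $u$ by $\bar u$, we first smooth $U$ by setting $U'=(1-\ell^4\Delta)^{-1}U$. Then
\[
\|U-U'\|_1\leq\ell^4\|\Delta U\|_1\leq2\ell^4\|\theta\zeta\|_1,\qquad\|\nabla^2U'\|_2^2\leq C\ell^{-4}Q,
\]
where the second bound follows by Fourier transform. Since $u$ is bounded and $\kappa\leq\ell^{-4}$, we obtain
\begin{align*}
|(u,\cK(U-U'))|&\leq C\sqrt\kappa\,\ell^4\|\theta\|_\infty\|\theta\zeta\|_1,\\
|(u-\bar u,\cK U')|&\leq C\ell\|\nabla\cK U'\|_1\leq C\ell^{-1}\sqrt{\kappa Q},\\
|(\bar u,\cK U')|&\leq C\|\theta\bar u\|_2\sqrt{\kappa Q}\leq c\,(\theta^2,|\bar u|)+C\kappa Q,
\end{align*}
with $c$ as in \eqref{bal}. Replacing $W_\rho(\eta)$ by its average costs $C\ell\sqrt\kappa$. Take $n=\lceil T^\gamma\rceil$, and let $\chi(x)$ be the indicator that the empirical law in the cube at $x$ is not $n$-balanced. By \eqref{bal},
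\[
\cL Q\leq C\kappa Q+CT^{-\gamma}+Z,\qquad Z=C\sqrt\kappa\,\ell^4\|\theta\|_\infty\|\theta\zeta\|_1+C(\theta^2,\chi).
\]
By \eqref{unbal} and \eqref{total}, $\int_0^T\E Z\,\dd t\leq CT^{1/2+4\epsilon}$.

\smallskip\noindent\emph{The size of $Q$.}
By independence, $\E Q_0\leq C\sG(x,x)\leq CT^{1-\alpha}$. Stop the process when $Q$ exceeds $T$, and let $\mathcal M$ be the martingale part of $Q$. By \eqref{jump}, its predictable variation grows at rate at most $C\|\theta\|_\infty^2(Q+1)$, so $\E\mathcal M_T^2\leq CT^{2-\alpha}$. Thus, outside an event of probability $CT^{-\alpha+5\epsilon}$, each of $Q_0$, $\int_0^TZ\,\dd t$ and $\sup_{t\leq T}|\mathcal M_t|$ is at most $T^{1-\gamma}$. In that case Gronwall's inequality shows that the process is not stopped, and that $Q\leq CT^{1-\gamma}$ on $[0,T]$.

For every $f$ on $B$, the Cauchy-Schwarz inequality gives
\[
(\beta\zeta,f)^2\leq Q\,\big(\beta f/\theta,(\kappa-\Delta)(\beta f/\theta)\big)\leq CQ\,T^{d\gamma'}|B|\,\Theta^{-1}\big(\|f\|_2^2+\Theta\cE_B(f)\big).
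\]
Take $f=J\beta\zeta$. We see that $Q\leq CT^{1-\gamma}$ implies $(\beta\zeta,J\beta\zeta)\leq CT^{-\gamma'}|B|$, and hence $\mathcal S$.
\end{proof}

\subsection{Counting piles}

In this subsection and the next, $\mu$ is any translation invariant measure with density $\rho$, and $\E=\E_\mu$. Let $k_*$ be a power of two such that $K:=k_*^2\asymp T^{\alpha-\epsilon}$, and put
\[
\err=\frac1K+\Theta\cD(\mu).
\]
Let $A=T^{\gamma''}$, where $\gamma''>0$ is small and will be fixed at the end. We write $X\lesssim Y$ if $X\leq CA^{c_0}Y$ with an exponent $c_0$ that depends only on $b$. Constants may depend on $\gamma''$, so this notation absorbs powers of $\log T$.

A \emph{$k$-pile} is a site with at least $k$ particles. Nearby piles tend to merge, and so they can persist only at the price of dissipation.

\begin{lemma}\label{merge}
There is an integer $m\geq2$, independent of $T$, such that for $\sqrt A\leq k\leq k_*$ and every box with $|\Lambda|\leq k^2$,
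\[
\mu(\Lambda\text{ contains at least $m$ $k$-piles})\leq C|\Lambda|\err .
\]
\end{lemma}
\begin{proof}
The probability that $\Lambda$ holds more than $K$ particles is at most $\rho|\Lambda|/K$. Let $\mathcal A_m$ be the event that it holds at most $K$ particles and at least $m$ $k$-piles. For $\eta\in\mathcal A_m$ with $m\geq2$, let $y$ be the first site of maximal height in $\Lambda$, in some fixed order. Let $x$ be another $k$-pile, and put $j=\eta_x$. Move the particles from $x$ to $y$ one by one. Let $\eta^i$ be the configuration with $i$ particles left at $x$, and let $\xi^i=\eta^i-\delta_x=\eta^{i-1}-\delta_y$. Note that $\eta^0\in\mathcal A_{m-1}$.

Write $\pi=\nu^{\otimes N}$ and $f=\sqrt{\mu/\pi}$, so that $\Psi_z(\xi)=\sqrt{\pi(\xi)}f(\xi+\delta_z)$. The height at $y$ at most doubles along the path. Hence $\pi(\eta)\leq Cj^{-b}\pi(\eta^0)$ and $\pi(\eta)\leq C(i/j)^b\pi(\xi^i)$. Telescoping $f$ along the path gives
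\[
\mu(\eta)\leq Cj^{-b}\mu(\eta^0)+Cj\sum_{i=1}^j(i/j)^b\big(\Psi_x(\xi^i)-\Psi_y(\xi^i)\big)^2 .
\]
The last square is at most $\mathfrak r\,\cE_\Lambda(\Psi(\xi^i))$, where $\mathfrak r$ is the largest effective resistance in $\Lambda$. We have $\mathfrak r\leq K$ if $d=1$, and $\mathfrak r\leq C\log T$ if $d\geq2$. In both cases $K^2\mathfrak r\leq C\Theta$. It is this inequality that determines $\alpha$.

Now sum over $\eta$. Given $x$ and $j$, either of $\eta^0$ and $\xi^i$ determines $y$, as its first highest site other than $x$, and hence determines $\eta$. Further, $i=\xi^i_x+1$ and $\sum_{j\geq i}j(i/j)^b\leq Ci^2$. The configurations $\xi$ that occur satisfy $\sum_{x\in\Lambda}(\xi_x+1)^2\leq4K^2$. With \eqref{local} we get
\[
\mu(\mathcal A_m)\leq Ck^{3-b}\mu(\mathcal A_{m-1})+C\Theta|\Lambda|\cD(\mu).
\]
Iterate this, and choose $m$ so large that $A^{(3-b)(m-1)/2}\leq1/T$.
\end{proof}

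\head{Overfull boxes}
Subdivide $B$ repeatedly, halving all sides as evenly as possible, down to single sites. We call the resulting boxes, including $B$, \emph{dyadic}. From now on $k$ runs through the levels $1,2,4,\dots,k_*$. A dyadic box $\Lambda$ is \emph{$k$-overfull} if it contains more than $A(1+|\Lambda|/k^2)$ $k$-piles. Let $O_k$ be the number of $k$-piles that lie in some $k$-overfull box.

\begin{lemma}\label{over}
$\E O_k\lesssim|B|\err$.
\end{lemma}
\begin{proof}
There are no overfull boxes if $k^2\leq A$, so let $k^2>A$. Call a dyadic box \emph{heavy} if it has volume at most $k^2$ and contains at least $m$ $k$-piles. Call a $k$-pile \emph{crowded} if it lies in a heavy box. A crowded pile lies in a non-heavy child of a heavy box. So the number of crowded piles is at most $2^dm$ times the number of heavy boxes. By lemma~\ref{merge}, its mean is at most $C|B|\err\log T$.

A dyadic box $\Lambda$ contains at most $3^dm(1+|\Lambda|/k^2)$ $k$-piles that are not crowded. Hence at least half of the $k$-piles in an overfull box are crowded. Sum over the maximal overfull boxes, which are disjoint.
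\end{proof}

\head{A stopping level}
For $x\in B$, let $k_x$ be the first level $k$ at which some dyadic box containing $x$ is $k$-overfull even if $x$ itself is not counted. If there is no such level, let $k_x=k_*$. Then $k_x\geq2$, and $k_x$ does not depend on $\eta_x$. The union of the $k$-overfull boxes has volume at most $k^2O_k$. The number of $k_*$-piles in $B$ is at most $O_{k_*}+2A|B|/K$. So lemma~\ref{over} gives
\begin{equation}\label{defect}
\frac1{|B|}\sum_{x\in B}\E\big[\1_{\eta_x\geq k_x}+k_x^{-2}\big]\lesssim\err .
\end{equation}
Define the weights $w_x=(1+\eta_x)^2\1_{\eta_x\leq k_x}$. For every configuration and every dyadic box,
\begin{equation}\label{weights}
\sum_{x\in\Lambda}w_x\lesssim K+|\Lambda| .
\end{equation}
Indeed, a site with $1\leq\eta_x\leq k_x$ satisfies $k\leq\eta_x\leq2k$ for some level $k<k_x$. If $\Lambda$ contains such a site for a given $k$, then $\Lambda$ contains at most $1+A(1+|\Lambda|/k^2)$ $k$-piles.

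\subsection{Entropy is bounded by dissipation}

\begin{prop}\label{lsi}
Every translation invariant $\mu$ with density $\rho$ satisfies
\[
h(\mu)\lesssim\Theta\cD(\mu)+\frac1K+\mu(\mathcal S^c).
\]
\end{prop}

We will look at the law of $\eta_x$ given the other sites, but without revealing the heights of the piles above $k_x$. Moving a particle between $x$ and such a pile then looks like creating or destroying a particle at $x$. Small dissipation therefore forces this conditional law to be close to $\nu$.

\head{Reduction to one site}
Fix $x\in B$. Let $\mathcal G_k$ be generated by the variables $\eta_y\wedge k$, for all sites $y\neq x$ of the torus. Then $k_x$ is a stopping time for this filtration. Let $p_k$ and $p_*$ be the conditional laws of $\eta_x$ given $\mathcal G_k$ and $\mathcal G_{k_x}$, respectively. Let $\mathsf h(p)=\sum_j(\sqrt{p(j)}-\sqrt{\nu(j)})^2$. We claim that
\begin{equation}\label{onesite}
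h(\mu)\lesssim\E\,\mathsf h(p_*)+\mu(\eta_x\geq k_x)+1/T .
\end{equation}
Reveal $\eta\wedge k$ successively for $k=0,1,2,4,\dots,k_*$, and finally reveal $\eta$. By the chain rule, $h(\mu)$ is the sum of the $O(\log T)$ corresponding conditional relative entropies per site. The last of these is at most
\[
\E\big[\1_{\eta_x\geq k_*}\log(1/\nu(\eta_x))\big]\leq C\mu(\eta_x\geq k_*)\log T+C/T .
\]
For the others we use Han's inequality \citep[Chapter 4]{BLM}. It says that the relative entropy with respect to a product measure is at most the sum, over the sites, of the expected relative entropy of the law at that site given all other sites.

Let $k<k'$ be consecutive levels. Given $\eta\wedge k$, the reference law of $\eta\wedge k'$ is a product. By Han's inequality and translation invariance, this step contributes at most $\E H_k(p_{k'})$. Here $H_k(p)$ is the conditional relative entropy of $j\wedge k'$ given $j\wedge k$, when $j$ has law $p$ and reference law $\nu$. All reference probabilities involved are at least $T^{-C}$, and $s\log s-s+1\leq C(1+\log^+s)(\sqrt s-1)^2$. Hence
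\[
H_k(p)\leq C\log T\,\min\big\{p([k,\infty)),\,\mathsf h(p)\big\}.
\]
On $\{k_x\leq k\}$ use the first bound. On $\{k_x\geq k'\}$ use the second, together with $p_{k'}=\E[p_*|\mathcal G_{k'}]$ and the convexity of $\mathsf h$. This proves \eqref{onesite}.

\head{A Hardy inequality}
Let $\varphi=\sqrt{p_*/\nu}$. We have
\[
(\varphi(i)-\varphi(0))^2\leq i\sum_{j<i}(\varphi(j+1)-\varphi(j))^2,\qquad\sum_{i>j}i\nu(i)\leq C(1+j)^2\nu(j).
\]
Also $\mathsf h(p_*)\leq4\sum_i\nu(i)(\varphi(i)-\varphi(0))^2$ and $\varphi(0)\leq C$. Splitting this sum at $i=k_x$ gives
\[
\mathsf h(p_*)\leq C\sum_{j<k_x}(1+j)^2\Big(\sqrt{g(j+1)p_*(j+1)}-\sqrt{p_*(j)}\Big)^2+Cp_*([k_x,\infty))+Ck_x^{-2}.
\]
Let $\Omega$ run through the sets obtained by intersecting an atom of $\mathcal G_{k_x}$ with $\{\eta_x=j\}$, for $j<k_x$. Write $\|f\|_\Omega^2=\sum_{\eta\in\Omega}f(\eta)^2$. The expectation of the sum over $j$ above equals
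\[
I_x=\sum_\Omega(1+j)^2\Big(\|\Psi_x\|_\Omega-\sqrt{\mu(\Omega)}\Big)^2 .
\]
In view of \eqref{defect} and \eqref{onesite}, it remains to prove that
\begin{equation}\label{goal}
\frac1{|B|}\sum_{x\in B}I_x\lesssim\err+\mu(\mathcal S^c).
\end{equation}

\head{The reservoir}
Keep $x$ fixed. For $y\in B$ define
\[
\sigma_y=\beta_y(\eta_y-k_x)_+\1_{y\neq x},\qquad u=1+J\sigma,\qquad\tau_y=\frac{\sigma_y}{u_y},\qquad S=\sum_{y\in B}\tau_y .
\]
Thus $\sigma$ is the mass that $\mathcal G_{k_x}$ does not reveal. Dividing by $u$ discounts it where it is too concentrated. We need three properties of $\tau$.

\smallskip\noindent\textbf{(I)} \emph{For every $f$ on $B$, with mean $f_B$, we have $\sum_y\tau_y(f_y-f_B)^2\leq C\Theta\cE_B(f)$.}

For each edge, $(u_y-u_z)(f_y^2/u_y-f_z^2/u_z)\leq(f_y-f_z)^2$. Since $(1-\Theta\Delta_B)u=1+\sigma$, summing gives $\sum\tau f^2\leq\sum f^2+\Theta\cE_B(f)$. Apply this to $f-f_B$ and use the Poincar\'e inequality.

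\smallskip\noindent\textbf{(II)} \emph{Removing a particle from a site $y\neq x$ with $\eta_y>k_x$ changes $\tau$ by at most $3$ in $\ell^1$.}

The level $k_x$ does not change. The value $\sigma_y$ drops by at most $1$. Each $u_z$ drops by at most $J(z,y)\leq1$ and stays at least $1$, so it stays at least $u_z/2$. The change is therefore at most $1+2J(\sigma/u^2)(y)$. By convexity of $s\mapsto1/s$,
\[
(1-\Theta\Delta_B)(1-1/u)\geq1-\frac1u+\frac{1+\sigma-u}{u^2}\geq\frac{\sigma}{u^2}.
\]
Applying $J$ gives $J(\sigma/u^2)\leq1$.

\smallskip\noindent\textbf{(III)} \emph{There are a constant $c_1>0$ and an event $\mathcal B$, not depending on $x$, such that $\mu(\mathcal B)\lesssim\err+\mu(\mathcal S^c)$ and $S\geq c_1|B|$ on $\mathcal B^c\cap\{\eta_x\leq k_x\}$.}

Choose a level $n\asymp A^2$, and put $a=\beta/\sum\beta$. Let $\mathcal B^c$ be the event that $\mathcal S$ holds, $p^a$ is $n$-balanced, and $B$ is not $n$-overfull. The bound on $\mu(\mathcal B)$ follows from \eqref{unbal} with $q=1$ and from lemma~\ref{over}. We have
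\[
\eta_y\wedge k_x\leq\eta_y\1_{\eta_y<n}+n\1_{\eta_y\geq n}+\sum_{\text{levels }n\leq k<k_x}k\1_{\eta_y\geq k}.
\]
On $\mathcal B^c$, the first inequality in \eqref{bal} and the definition of $k_x$ therefore give
\[
\sum_{y\neq x}\beta_y(\eta_y\wedge k_x)\leq\rho_c\sum\beta+CA|B|/n .
\]
On $\mathcal S$ we have $\sum\beta\eta=\rho\sum\beta+o(|B|)$, because $J1=1$. We also have $(\sigma,J\sigma)\leq(\beta\eta,J\beta\eta)\leq C|B|$. Since $\rho>\rho_c$ and $\eta_x\leq k_*=o(|B|)$, it follows that $\sum\sigma\asymp|B|$. By the Cauchy-Schwarz inequality, $S\geq(\sum\sigma)^2/\sum\sigma u\geq c_1|B|$.

\head{Exchange with the reservoir}
Put
\[
\omega_y=\frac{\tau_y}{\max(S,c_1|B|)},\qquad\Xi=\Big(\sum_y\omega_y\Psi_y^2\Big)^{1/2},\qquad\iota=\1_{S<c_1|B|}.
\]
Then $1-\iota\leq\sum_y\omega_y\leq1$. We will compare $\|\Xi\|_\Omega$ first with $\sqrt{\mu(\Omega)}$ and then with $\|\Psi_x\|_\Omega$.

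Adding a particle at a site $y\neq x$ with $\eta_y\geq k_x$ does not affect membership of $\Omega$. So \eqref{ibp} gives
\[
\|\Xi\|_\Omega^2=\sum_{\eta\in\Omega}\mu(\eta)X(\eta),\qquad X(\eta)=\sum_{y\in B\setminus\{x\}:\,\eta_y>k_x}g(\eta_y)\omega_y(\eta-\delta_y).
\]
The sum defining $X$ has at most $5A|B|/k_x^2$ terms, because the level $k_x/2$ precedes $k_x$. By (II) and the bound $|g(\eta_y)-1|\tau_y\leq C$, we get $|X-\sum_y\omega_y|\leq CA/k_x^2$. Hence
\begin{equation}\label{first}
\sum_\Omega(1+j)^2\Big(\|\Xi\|_\Omega-\sqrt{\mu(\Omega)}\Big)^2\leq\E\big[w_x(X-1)^2\big]\lesssim\E\big[k_x^{-2}+w_x\iota\big].
\end{equation}

Next, let $\Psi_B$ be the mean of $\Psi$ over $B$. By Minkowski's inequality and (I),
\[
(\Psi_x-\Xi)^2\leq2\sum_y\omega_y(\Psi_y-\Psi_x)^2+2\iota\Psi_x^2\leq C(\Psi_x-\Psi_B)^2+\frac{C\Theta}{|B|}\cE_B(\Psi)+2\iota\Psi_x^2 .
\]
Since $\iota$ and $k_x$ do not depend on $\eta_x$, we can apply \eqref{ibp} to the last term. This gives
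\begin{equation}\label{second}
\sum_\Omega(1+j)^2\|\Psi_x-\Xi\|_\Omega^2\leq C\sum_\eta w_x\Big[(\Psi_x-\Psi_B)^2+\frac{\Theta}{|B|}\cE_B(\Psi)\Big]+C\,\E[w_x\iota].
\end{equation}

\head{Summing over the box}
By the triangle inequality, $I_x$ is at most twice the sum of \eqref{first} and \eqref{second}. By \eqref{weights} we have $\sum_{x\in B}w_x\lesssim|B|$, and by (III) we have $w_x\iota\leq w_x\1_{\mathcal B}$. Together with \eqref{local} and \eqref{defect}, this takes care of every term except the one containing $(\Psi_x-\Psi_B)^2$.

For that term, telescope along the dyadic boxes containing $x$. Let $\ell_\Lambda$ be the longest side of $\Lambda$. By the Poincar\'e inequality, the means of $\Psi$ over $\Lambda$ and over one of its children differ by at most $C(\ell_\Lambda^{2-d}\cE_\Lambda(\Psi))^{1/2}$. By \eqref{weights},
\[
\sum_{x\in B}w_x(\Psi_x-\Psi_B)^2\lesssim\sum_{\Lambda\text{ dyadic}}\big(K\ell_\Lambda^{2-d}+\ell_\Lambda^2\big)\cE_\Lambda(\Psi)\lesssim\Theta\,\cE_B(\Psi),
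\]
since $K$ and $\ell_\Lambda$ are both at most $C\sqrt\Theta$. Summing over $\eta$ and using \eqref{local} proves \eqref{goal}, and with it proposition~\ref{lsi}.\qed

\subsection{The height of the piles}

\head{Decay of the entropy}
Choose $\gamma''$ so small that the power of $A$ in proposition~\ref{lsi} is at most $T^{\gamma'/2}$. With lemma~\ref{spread} we obtain, for large $T$,
\[
h(\mu_t)\leq T^{1-\gamma'}\cD(\mu_t)+T^{-\alpha+6\epsilon}\qquad\text{for all }t\leq T .
\]
Since $h(\mu_0)\leq C$, inequality \eqref{diss} gives $h(\mu_T)\leq C\exp(-T^{\gamma'})+T^{-\alpha+6\epsilon}$. As $\epsilon$ was arbitrary, proposition~\ref{decay} follows.\qed

\head{The piles are large}
Now let $\epsilon$ be as in theorem~\ref{thmB}, and let $p_t$ be the law of $\eta_x(t)$. Relative entropy with respect to a product measure is superadditive, so $\mathsf h(p_t)\leq H(p_t|\nu)\leq h(\mu_t)$. For $n=t^{\alpha-\epsilon}$, the triangle inequality and proposition~\ref{decay} give
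\[
\bigg|\Big(\sum_{j<n}jp_t(j)\Big)^{1/2}-\Big(\sum_{j<n}j\nu(j)\Big)^{1/2}\bigg|\leq\sqrt{n\,h(\mu_t)}\longrightarrow0 .
\]
The mean of $p_t$ is $\rho$, and therefore
\begin{equation}\label{large}
\E\big[\eta_x(t)\1\{\eta_x(t)\geq t^{\alpha-\epsilon}\}\big]\longrightarrow\rho-\rho_c .
\end{equation}
In particular $\E\,\eta_x(t)^2\geq t^{\alpha-o(1)}$.

\head{The piles are not too large}
For $\kappa\in(0,1]$ let $\sG=(\kappa-\Delta)^{-1}$ and $Y(t)=1+\E\la\eta(t),\sG\eta(t)\ra$. Then $Y(0)\leq C/\kappa$. Apply \eqref{gen} to $F=\la\eta,\sG\eta\ra$. Since $\sG(x,x)$ does not depend on $x$,
\[
F(\eta+\delta_x)-F(\eta+\delta_y)=\frac2N\big(\sG\eta(x)-\sG\eta(y)\big).
\]
For neighbours $x$ and $y$, adding a particle at $x$ changes $\sG\eta(x)-\sG\eta(y)$ by at most $1$. So the Cauchy-Schwarz inequality and \eqref{ibp} give $|Y'(t)|\leq C\sqrt{\cD(\mu_t)Y(t)}$. By \eqref{diss}, we have $\int_s^{2s}\sqrt{\cD(\mu_{s'})}\,\dd s'\leq\sqrt{s\,h(\mu_s)}$. Summing over dyadic time intervals and using proposition~\ref{decay}, we find
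\[
\sG(x,x)\,\E\,\eta_x(t)^2\leq Y(t)\leq C/\kappa+t^{1-\alpha+o(1)} .
\]
If $d\geq2$, take $\kappa=1$. If $d=1$, take $\kappa=t^{-2/3}$, for which $\sG(x,x)\geq ct^{1/3}$. In both cases $\E\,\eta_x(t)^2\leq t^{\alpha+o(1)}$.

\head{Conclusion}
We have proved both bounds on the second moment. The upper bound implies that the mass in piles higher than $t^{\alpha+\epsilon}$ tends to zero. Together with \eqref{large}, this proves theorem~\ref{thmB}.\qed

\section*{Appendix}

\begin{lemma*}
In the setting of section~\ref{coarse} there are $c,C>0$ such that, for all large $n$, every $n$-balanced probability measure $p$ satisfies \eqref{bal}.
\end{lemma*}
\begin{proof}
Put $\lambda=p(g)$ and $z_k=p(k)/\nu(k)$. Then $z_k\leq C(1+k)^b$, and for $k\leq n^4$
\[
|z_{k+1}-\lambda z_k|=|F_k(p)|/\nu(k)\leq Cn^{-12}.
\]
Suppose that $\lambda\geq1+n^{-2}$. Iterating downwards from $n^4$ gives, for $k\leq n^4/2$,
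\[
z_k\leq C\lambda^{-n^4/2}n^{4b}+Cn^{-8}\leq Cn^{-8}.
\]
So $p$ gives mass at most $Cn^{-8}$ to $[0,n^4/2]$. Then $\lambda=p(g)\leq1+Cn^{-4}$, which is a contradiction for large $n$. Hence $\lambda<1+n^{-2}$.

Let $\lambda_*=\lambda\wedge1$. Iterating upwards gives $z_k=z_0\lambda_*^k+O(1/n)$ for $k<n$. In other words, there is a bounded $\vartheta\geq0$ such that
\[
p(k)=\vartheta\nu_{\lambda_*}(k)+O(\nu(k)/n)\qquad\text{for }k<n .
\]
Summing over $k<n$ gives $p([n,\infty))=1-\vartheta+O(1/n)$. In particular $\vartheta\leq1+C/n$. Since $R(\lambda_*)\leq\rho_c$, the first inequality in \eqref{bal} follows.

For the second, note that $\Phi(\rho)=1$, so that $W_\rho(k)=1-b+O(1/k)$. By \eqref{sign},
\[
p(W_\rho)=-\vartheta(1-\lambda_*)(\rho-R(\lambda_*))-(1-\vartheta)(b-1)+O(1/n)\leq-c(1-\lambda_*)+C/n,
\]
with $c=\min(\rho-\rho_c,1)$. Finally, $|\lambda-1|\leq1-\lambda_*+n^{-2}$.
\end{proof}

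\end{document}
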